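\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cur}{\mathbf{j}}
\newcommand{\eps}{\epsilon}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Stable abelian Higgs fields beyond Euclidean energy growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

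\begin{abstract}
Badran proved that stable solutions of the self-dual abelian Higgs equations are vortices if their energy grows quadratically in $\R^4$, or linearly in $\R^3$. We extend both results to fields that do not exceed the critical magnetic field, a condition which is automatic when the energy in $B_R\subset\R^n$ is $o(R^n)$. In every even dimension, quadratic growth is needed only for the Bradlow excess, and this condition is also necessary. In $\R^3$ no growth assumption is needed: every such stable solution is a two-dimensional Bogomolnyi vortex. In particular, linear growth can be relaxed to $o(R^3)$, which is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Let $u$ be a section of a Hermitian line bundle over $\R^n$ and let $\nabla$ be a metric connection with real curvature $F$. The self-dual Yang--Mills--Higgs energy is
\[
E(u,\nabla)\coloneqq\frac12\int e(u,\nabla),\qquad e(u,\nabla)\coloneqq|\nabla u|^2+|F|^2+h^2,\qquad h\coloneqq\frac12(1-|u|^2).
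\]
A \emph{solution} is a smooth critical point. It is \emph{stable} if the second variation is nonnegative on compactly supported perturbations. Rescaled solutions concentrate on minimal submanifolds of codimension two \cite{PS}, and entire stable solutions are the local models for a regularity theory of stable ones.

Classification theorems for such models are usually proved first under the growth rate of a flat interface. This assumption has recently been removed in two neighbouring problems. Bounded stable solutions of the Allen--Cahn equation in $\R^3$ are one-dimensional \cite{CFFFS,LLWWWW}. Complete oriented stable minimal surfaces in $\R^4$ are holomorphic \cite{LWZ}, which removes parabolicity from Micallef's theorem \cite{Mic}. In the abelian Higgs model the assumption is restrictive, since it excludes every vortex lattice.

\medskip

Let $n$ be even and let $J$ be a constant orthogonal complex structure. We call
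\[
e_J(u,\nabla)\coloneqq 2|(\nabla u)^{0,1}_J|^2+4|F^{0,2}_J|^2+(\Lambda_JF-h)^2
\]
the \emph{Bradlow excess}, where $\Lambda_J$ is the contraction with the K\"ahler form. Pairs with $e_J\equiv0$ are the \emph{Bradlow vortices} \cite{Bra}, and they minimise the energy under compactly supported perturbations. In $\R^3$, a \emph{two-dimensional Bogomolnyi vortex} \cite{Bog} is a pair satisfying, in some orthonormal coordinates,
\begin{equation}\label{eq:bogo}
\nabla_1u+i\nabla_2u=0,\qquad \nabla_3u=0,\qquad F=h\,dx^1\wedge dx^2 .
\end{equation}

Badran \cite{Bad} proved that a stable solution in $\R^4$ with $\int_{B_R}e\le CR^2$ is a Bradlow vortex. He deduced that a stable solution in $\R^3$ with $\int_{B_R}e\le CR$ satisfies \eqref{eq:bogo}. His test pairs were then used by Badran, Guaraco and Halavati \cite{BGH} to show that stable solutions of bounded energy on three-manifolds converge to geodesics, and by Jin \cite{Jin} on the round three-sphere. For closed surfaces see \cite{Che,NO}.

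We work under the pointwise condition
\begin{equation}\label{eq:field}
|F|_*\coloneqq\tfrac12\tr\sqrt{-F^2}\le\tfrac12 ,
\end{equation}
where $F$ is viewed as a skew-symmetric matrix. In $\R^3$ it reads $|F|\le\frac12$, and $\frac12$ is the critical magnetic field of the model. By Lemma \ref{lem:field}, condition \eqref{eq:field} holds for every solution with $\int_{B_R}e=o(R^n)$. It also allows energy of order $R^n$, as for vortex lattices.

Our first result moves the growth assumption from the energy to the excess.

\begin{theorem}\label{thm:excess}
Let $n\ge4$ be even and let $(u,\nabla)$ be a stable solution in $\R^n$ satisfying \eqref{eq:field}. Suppose that, for some constant orthogonal complex structure $J$,
\begin{equation}\label{eq:excess}
\int_{B_R}e_J(u,\nabla)\le CR^2\qquad\text{for all }R\ge1 .
\end{equation}
Then $(u,\nabla)$ is a Bradlow vortex for some constant orthogonal complex structure $J'$.
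\end{theorem}

Since $e_J\le C_ne$, this contains \cite[Theorem 1]{Bad}. Unlike quadratic energy growth, \eqref{eq:excess} is necessary for the conclusion. Our second result removes the growth assumption altogether in dimension three.

\begin{theorem}\label{thm:three}
Every stable solution in $\R^3$ with $|F|\le\frac12$ is a two-dimensional Bogomolnyi vortex.
\end{theorem}

Conversely, every solution of \eqref{eq:bogo} is stable and has $|F|=h\le\frac12$. Theorem \ref{thm:three} and Lemma \ref{lem:field} give the following.

\begin{corollary}\label{cor:three}
A stable solution in $\R^3$ is a two-dimensional Bogomolnyi vortex if $\int_{B_R}e=o(R^3)$. The same holds if $\int_{B_R}e=O(R^3)$ and $\limsup_{R\to\infty}R^{-3}\int_{B_R}|u|^2>0$.
\end{corollary}

The constant $\frac12$ and the rate $o(R^3)$ are optimal. Indeed, for $b_0>\frac12$ the normal state $u\equiv0$, $F=b_0\,dx^1\wedge dx^2$ is stable, because the spectrum of $\nabla^*\nabla$ starts at $b_0$. It has cubic energy growth and is not a vortex.

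We have not been able to remove \eqref{eq:excess} in $\R^4$, which would be the full analogue of \cite{LWZ}. Theorem \ref{thm:three} does so for solutions invariant in one direction.

\subsection{Outline of the proof}
Both theorems rest on one inequality, Proposition \ref{prop:dirac}. It concerns a Dirac operator $\D$ in which $u$ acts as a mass term. For a stable solution, $\|\D\Psi\|^2$ controls a nonlocal square which measures the failure of the first order equations. The operator has explicit zero modes, one of which has squared length $e_J$. Cutting it off proves Theorem \ref{thm:excess}.

For Theorem \ref{thm:three} we argue by duality. If the solution is not a vortex, the inequality lets us solve $\D\Psi=(f,0)$ in $L^2$ for compactly supported $f$. Pairing with a bounded zero mode shows that $\int|x||\Psi|^2=\infty$ for a suitable $f$. On the other hand, stability forces $\Psi$ to travel along almost straight lines. We express this by a tensor close to $|\Psi|^2\nu\otimes\nu$, where $\nu=*F/h$, whose divergence is very small. A Pohozaev identity then gives $\int|x||\Psi|^2<\infty$. Large regions where the solution is almost normal need a separate dimension count, Lemma \ref{lem:super}.

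Operators like $\D$ go back to Jackiw and Rossi \cite{JR}, and its explicit zero modes are those produced by supersymmetry, as in \cite{DDT}. On closed surfaces, Nagy and Oliveira \cite{NO} obtain unstable directions from the kernel of a first order operator. For minimal surfaces in $\R^4$, Li, Wu and Zhou \cite{LWZ} write a $\overline\partial$-energy as a sum of second variations and construct $L^2$ solutions by duality; Proposition \ref{prop:dirac} and Lemma \ref{lem:solve} are diffuse counterparts of these two steps. Testing a divergence-free field against the magnetic direction appears, under an energy bound, in \cite{BGH}.

\section{Setting}

\subsection{The abelian Higgs framework}
Let $n\ge3$. We write the connection as $\nabla^A=d-iA$, so that $F=dA$, and set $p\coloneqq\nabla^Au\in\C^n$. A dot denotes the complex \emph{bilinear} product on $\C^n$. Angled brackets denote Hermitian products, linear in the first entry, and $\|\cdot\|$ is the $L^2$ norm. The equations are
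\begin{equation}\label{eq:EL}
-\Delta_Au=hu,\qquad \sum_j\partial_jF_{jk}=-\Im(\bar up_k).
\end{equation}
By the Keller--Osserman theorem, a continuous $z\ge0$ with $\Delta z\ge z^2$ weakly in $\R^n$ vanishes. Applied to $(|u|^2-1)_+$, this gives $|u|\le1$. Set
\[
P\coloneqq-\Delta+|u|^2,\qquad P_A\coloneqq-\Delta_A+|u|^2,\qquad \|\varphi\|_P^2\coloneqq\int|\nabla\varphi|^2+|u|^2|\varphi|^2 .
\]
Let $G(x,y)>0$ be the minimal Green function of $P$ and $\G$ the corresponding integral operator. If $f$ is bounded with compact support, then $\G f$ tends to zero at infinity and lies in the $\|\cdot\|_P$-completion of $C_c^\infty$. We put $\|f\|_G^2\coloneqq\int\langle\G f,f\rangle=\|\G f\|_P^2$. A \emph{supersolution} is a function $\zeta$ with $P\zeta\ge0$.

The second variation along a complex function $\phi$ and a real one-form $\Phi$ is (see \cite[Section 2.1]{Bad})
\[
\int\langle(P_A-h)\phi,\phi\rangle+4\int\Phi\cdot\Im(\bar p\phi)+\|\Phi\|_P^2-\int\big(d^*\Phi+\Im(\bar u\phi)\big)^2 .
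\]
Drop the last term, minimise over $\Phi$, and average the results for $\phi$ and $i\phi$. Stability then gives
\begin{equation}\label{eq:stab}
\int\langle(P_A-h)\phi,\phi\rangle\ge2\sum_j\|\bar p_j\phi\|_G^2\qquad\text{for all }\phi\in C_c^\infty .
\end{equation}

\subsection{The Dirac operator}
Fix Hermitian matrices $\gamma_1,\dots,\gamma_n$ with $\gamma_j\gamma_k+\gamma_k\gamma_j=2\delta_{jk}$, and call the vectors they act on spinors. For $a\in\C^n$ set
\begin{gather*}
\gamma(a)\coloneqq\sum_j a_j\gamma_j,\qquad D\coloneqq\sum_j\gamma_j\partial_j,\qquad D_A\coloneqq\sum_j\gamma_j\nabla^A_j,\\
\widehat F\coloneqq-i\sum_{j<k}F_{jk}\gamma_j\gamma_k,\qquad M\coloneqq h-\widehat F .
\end{gather*}
In any orthonormal frame the matrices $-i\gamma_{2k-1}\gamma_{2k}$ are commuting involutions. All patterns of joint eigenvalues occur, because $\gamma_{2k}$ flips only the $k$-th sign. Hence the extreme eigenvalues of the Hermitian matrix $\widehat F$ are $\pm|F|_*$.

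On pairs of spinor fields $\Psi=(\psi,\lambda)$ we define the skew-symmetric operator
\[
\D\Psi\coloneqq(D_A\psi+u\lambda,\,-D\lambda-\bar u\psi).
\]
Since $D_A^2=\Delta_A+\widehat F$,
\begin{equation}\label{eq:weitz}
\D^*\D\Psi=\big(P_A\psi-\widehat F\psi-\gamma(p)\lambda,\ P\lambda-\gamma(\bar p)\psi\big).
\end{equation}
Equations \eqref{eq:EL} and $dF=0$ give $D_A\gamma(p)=-uM$ and $DM=-\bar u\gamma(p)$. Thus every constant spinor $\eps$ yields a zero mode
\[
\Z_\eps\coloneqq(z_\eps,M\eps),\qquad z_\eps\coloneqq\gamma(p)\eps,\qquad \D\Z_\eps=0 .
\]
In particular, by \eqref{eq:weitz},
\begin{equation}\label{eq:PM}
PM=\gamma(\bar p)\gamma(p)\ge0,\qquad Ph=|p|^2 .
\end{equation}
If $z_\eps\equiv0$, then $M\eps$ is harmonic and vanishes on $\{u\ne0\}$. Therefore
\begin{equation}\label{eq:rigid}
u\not\equiv0\ \text{ and }\ z_\eps\equiv0\quad\Longrightarrow\quad\Z_\eps\equiv0 .
\end{equation}

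Given $J$, choose an orthonormal frame with $Je_{2k-1}=e_{2k}$ and a unit spinor $\eps_J$ with $\gamma_{2k}\eps_J=i\gamma_{2k-1}\eps_J$ for all $k$. Then
\begin{align*}
z_{\eps_J}&=\sum_k(p_{2k-1}+ip_{2k})\gamma_{2k-1}\eps_J,\\
M\eps_J&=(h-\Lambda_JF)\eps_J+i\sum_{k<l}F(e_{2k-1}+ie_{2k},e_{2l-1}+ie_{2l})\gamma_{2k-1}\gamma_{2l-1}\eps_J .
\end{align*}
The spinors on the right lie in distinct joint eigenspaces, so
\begin{equation}\label{eq:ZJ}
|\Z_{\eps_J}|^2=e_J .
\end{equation}

The next lemma is a matrix form of the familiar bound $|F|\le h$; compare \cite{JT,PS}.

\begin{lemma}\label{lem:field}
For a solution in $\R^n$, condition \eqref{eq:field} is equivalent to $M\ge0$. It holds if $\int_{B_R}e=o(R^n)$. It also holds if $\int_{B_R}e=O(R^n)$ and $\limsup_{R\to\infty} R^{-n}\int_{B_R}|u|^2>0$.
\end{lemma}

\begin{proof}
If $M\ge0$ then $|F|_*\le h\le\frac12$. For a unit spinor $\eps$, the function $z=(-\langle M\eps,\eps\rangle)_+$ satisfies $\Delta z\ge|u|^2z$ by \eqref{eq:PM}. Under \eqref{eq:field} we have $z\le\frac12|u|^2$, so $\Delta z\ge2z^2$ and $z=0$.

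In general $z$ is subharmonic and $z^2\le C_ne$. By the mean value inequality, $z$ vanishes if the energy is $o(R^n)$, and is bounded if the energy is $O(R^n)$. In the latter case the averages of $z$ over $B_R$ tend to $\sup z$, while $\int_{B_R}|u|^2z\le CR^{n-2}$. Hence $(\sup z)\int_{B_R}|u|^2=o(R^n)$, which proves the last claim.
\end{proof}

When $M\ge0$, the minimality of $G$ and \eqref{eq:PM} give
\begin{equation}\label{eq:riesz}
M=\G\big(\gamma(\bar p)\gamma(p)\big)+M_\infty,\qquad M_\infty\ge0,\qquad PM_\infty=0 .
\end{equation}

\section{Proof of main results}

From now on $(u,A)$ is a stable solution satisfying \eqref{eq:field}.

\subsection{Classification in even dimension}
To a spinor field $\psi$ we associate the symmetric kernel
\[
\Xi(x,y)\coloneqq\gamma(p(y))\psi(x)+\gamma(p(x))\psi(y).
\]

\begin{proposition}\label{prop:dirac}
For every $\Psi=(\psi,\lambda)\in C_c^\infty$,
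\begin{equation}\label{eq:dirac}
\frac12\iint G|\Xi|^2+\int\langle M_\infty\psi,\psi\rangle+\big\|\lambda-\G(\gamma(\bar p)\psi)\big\|_P^2\le\|\D\Psi\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
Completing the square in $\lambda$, we obtain from \eqref{eq:weitz}
\[
\|\D\Psi\|^2-\big\|\lambda-\G(\gamma(\bar p)\psi)\big\|_P^2=\int\langle(P_A-h)\psi,\psi\rangle-\|\gamma(\bar p)\psi\|_G^2+\int\langle M\psi,\psi\rangle .
\]
Apply \eqref{eq:stab} to each component of $\psi$ and use the Clifford relation
\[
2\,p(x)\cdot\bar p(y)-\gamma(p(x))\gamma(\bar p(y))=\gamma(\bar p(y))\gamma(p(x)).
\]
This shows that the first two terms on the right add up to at least
\[
\iint G(x,y)\big\langle\gamma(p(x))\psi(y),\gamma(p(y))\psi(x)\big\rangle .
\]
By \eqref{eq:riesz}, the third term equals $\iint G(x,y)|\gamma(p(y))\psi(x)|^2+\int\langle M_\infty\psi,\psi\rangle$. Since $G$ is symmetric, the two double integrals sum to $\frac12\iint G|\Xi|^2$.
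\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:excess}]
If $u\equiv0$, then $F$ is bounded and harmonic. So $e_J$ is constant, and it vanishes by \eqref{eq:excess}. Assume $u\not\equiv0$.

Let $\eta\in C_c^\infty(B_{R^2})$ equal $1$ on $B_R$, with $|d\eta|\le C/(|x|\log R)$, and take $\Psi=\eta\Z_{\eps_J}$. On $B_R\times B_R$ we have $\Xi(x,y)=2\,(p(x)\cdot p(y))\eps_J$. By \eqref{eq:dirac}, \eqref{eq:ZJ} and \eqref{eq:excess},
\[
2\iint_{B_R\times B_R}G(x,y)\,|p(x)\cdot p(y)|^2\le\int|d\eta|^2e_J\le\frac C{\log R}.
\]
Letting $R\to\infty$, we find that the values of $p$ span an isotropic subspace of $\C^n$. It lies in a maximal isotropic subspace, which is the space of $(1,0)$-forms of an orthogonal complex structure $J'$. Thus $z_{\eps_{J'}}\equiv0$, and \eqref{eq:rigid} and \eqref{eq:ZJ} give $e_{J'}\equiv0$.
\end{proof}

\subsection{The defect in $\R^3$}
For the rest of the paper $n=3$, the $\gamma_j$ are the Pauli matrices, and $\lesssim$ denotes inequality up to an absolute constant. Write $b=*F$, so that $\widehat F=\gamma(b)$. Since $|u|\le1$ and $|b|\le\frac12$, elliptic regularity in local Coulomb gauges bounds all covariant derivatives of $u$ and $b$ by absolute constants. It also gives uniform interior estimates for $\D$ on unit balls.

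Each positive orthonormal frame has a unitary basis $\eps_1,\eps_2$ of $\C^2$ in which the $\gamma(e_j)$ are the standard Pauli matrices. We use upper indices for components in this basis and abbreviate $\Z_a=\Z_{\eps_a}$, $z_a=z_{\eps_a}$. With $v=p_3$, $\beta=p_1+ip_2$ and $q=p_1-ip_2$,
\[
z_1=(v,\beta),\qquad z_2=(q,-v),\qquad M\eps_1=(M_{11},M_{21})=(h-b_3,\,-b_1-ib_2).
\]
So \eqref{eq:bogo} says that $\Z_1\equiv0$ in some frame.

If $u\equiv0$, then $b$ is constant and \eqref{eq:stab} forces $|b|\ge\frac12$, so \eqref{eq:bogo} holds. If $u\not\equiv0$ and $z_\eps\equiv0$ for some $\eps\neq0$, then \eqref{eq:bogo} holds by \eqref{eq:rigid}. In the remaining case $M$ is positive definite, by \eqref{eq:riesz}. To prove Theorem \ref{thm:three} we therefore assume from now on that
\begin{equation}\label{eq:contra}
g\coloneqq h-|b|>0\quad\text{in }\R^3,
\end{equation}
and seek a contradiction. Set
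\[
\nu\coloneqq b/h,\qquad w\coloneqq1-|\nu|=g/h\in(0,1].
\]
A constant positive frame is \emph{adapted at $x$} if $b(x)=|b(x)|e_3$. In such a frame $M(x)=\operatorname{diag}(g,2h-g)$.

Fix $\Psi=(\psi,\lambda)\in C_c^\infty$. For each $x$ consider the Hilbert space $\mathcal H_x=L^2(G(x,y)dy)\oplus\C$. Every nonnegative $2\times2$ matrix has the form $T^*T$ with $T$ traceless, so we can pick $p_\infty\in\C^3$ with $\gamma(\bar p_\infty)\gamma(p_\infty)=M_\infty(x)$. We regard $p$ as the element $p\oplus p_\infty$ of $\mathcal H_x^3$, and $\psi$ as the element $\psi\oplus0$ of $\mathcal H_x^2$. By \eqref{eq:riesz},
\begin{equation}\label{eq:gram}
\begin{gathered}
\langle z_\eps,z_{\eps'}\rangle_x=\langle M(x)\eps,\eps'\rangle,\qquad \|\psi\|_x^2=\G(|\psi|^2)(x),\\
\langle\psi,z_\eps\rangle_x=\langle\lambda_0(x),\eps\rangle,\qquad\text{where }\lambda_0\coloneqq\G(\gamma(\bar p)\psi).
\end{gathered}
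\end{equation}
Let $X(x)$ be the norm of $\Xi$ in $(\mathcal H_x\otimes\mathcal H_x)^2$. Explicitly,
\begin{equation}\label{eq:X}
\begin{gathered}
X(x)^2=\int G(x,y)\zeta_y(x)\,dy,\\
\zeta_y(x)\coloneqq\int G(x,y')|\Xi(y,y')|^2dy'+2\langle M_\infty(x)\psi(y),\psi(y)\rangle .
\end{gathered}
\end{equation}
Each $\zeta_y$ is a bounded nonnegative supersolution, and \eqref{eq:dirac} gives
\begin{equation}\label{eq:zeta}
\int\zeta_y(y)\,dy\le2\|\D\Psi\|^2 .
\end{equation}

\begin{lemma}\label{lem:alg}
In a frame adapted at $x$, let $\sigma=\langle\psi,z_2\rangle_x/\|z_2\|_x^2$. Then, at $x$,
\[
g\|\psi\|_x\lesssim\sqrt h\,X,\qquad g|\sigma|+\sqrt g\,\|\psi-\sigma z_2\|_x\lesssim X .
\]
\end{lemma}

\begin{proof}
All norms in this proof are those of $\mathcal H_x$ and its tensor powers. By \eqref{eq:gram},
\[
\|v\|^2+\|\beta\|^2=g,\qquad\|q\|^2+\|v\|^2=2h-g,\qquad\langle v,q\rangle=\langle\beta,v\rangle .
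\]
In particular $\|q\|\ge\|\beta\|$. We compute in the symmetric algebra, with $aa'=a\otimes a'+a'\otimes a$. If $a$ has degree one and $\Theta$ has degree two, then $\|a\Theta\|$ is comparable to $\|a\|\|\Theta\|$, since the cross terms produced by symmetrisation are nonnegative.

For $\psi=(s,t)$ we have $\Xi=(vs+qt,\ \beta s-vt)$. With $\Theta=v^2+q\beta$,
\[
v\Xi^1+q\Xi^2=s\Theta,\qquad\beta\Xi^1-v\Xi^2=t\Theta,
\]
so $\|\Theta\|\|\psi\|\lesssim\sqrt hX$. Moreover
\[
\|\Theta\|^2=4\|v\|^4+2\|q\|^2\|\beta\|^2+2|\langle q,\beta\rangle|^2+8|\langle v,\beta\rangle|^2\ge g^2 .
\]
This proves the first estimate. As $|\sigma|\le\|\psi\|/\sqrt h$, it also gives $g|\sigma|\le|\sigma|\|\Theta\|\lesssim X$.

The remaining estimate follows from the first one if $w\ge\frac12$. Suppose $w\le\frac12$, and now write $(s,t)=\psi-\sigma z_2$. Its kernel is $\Xi'=\Xi-\sigma(0,\Theta)$, so $\|\Xi'\|\lesssim X$. Orthogonality to $z_2$ means $\langle s,q\rangle=\langle t,v\rangle$. Expanding,
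\begin{align*}
\tfrac12\|\Xi'\|^2&=g\|s\|^2+(2h-g)\|t\|^2+|\langle q,t\rangle|^2+|\langle\beta,s\rangle|^2+3|\langle v,t\rangle|^2\\
&\quad+|\langle s,v\rangle|^2-2\Re\big(\langle\beta,t\rangle\langle s,v\rangle\big).
\end{align*}
The second line is at least $-g\|t\|^2$, and $2h-2g\ge g$. This concludes the proof.
\end{proof}

\begin{lemma}\label{lem:solve}
Let $r\ge1$. For every $f\in C_c^\infty(B_r;\C^2)$ there is a smooth solution of $\D\Psi_f=(f,0)$ in $\R^3$, depending linearly on $f$, with
\[
\|\Psi_f\|^2\lesssim r^3\Big(\inf_{B_{r+1}}g\Big)^{-2}\|f\|^2 .
\]
\end{lemma}

\begin{proof}
Let $B$ be a unit ball and $\zeta\ge0$ a supersolution. The weak Harnack inequality \cite[Theorem 8.18]{GT} gives $\|\zeta\|_{L^2(B)}\lesssim\inf_B\zeta$. Hence $\G(1_B\zeta)\lesssim\zeta$ on $B$, and then everywhere by the maximum principle. For $\Psi\in C_c^\infty$, \eqref{eq:X} and \eqref{eq:zeta} now give $\int_BX^2\lesssim\|\D\Psi\|^2$. Since $G\gtrsim1$ on $B\times B$, Lemma \ref{lem:alg} yields $(\inf_Bg)^2\int_B|\psi|^2\lesssim\|\D\Psi\|^2$.

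Cover $B_r$ by $O(r^3)$ unit balls centred in $B_r$. We see that $\D\Psi\mapsto-\int\langle\psi,f\rangle$ is a well defined functional on $\D(C_c^\infty)\subset L^2$, with the stated bound. Let $\Psi_f$ be its Riesz representative in the closure of this subspace.
\end{proof}

\subsection{Hardy weights and almost normal regions}
We call $V\ge0$ a \emph{Hardy weight} if $\int V|\varphi|^2\lesssim\|\varphi\|_P^2$ for all $\varphi\in C_c^\infty$, hence for all $\varphi$ in the completion. Examples are $|u|^2$ and $R^{-2}1_{B_{2R}}$. Another is $|p|^2$, because $h$ is a positive supersolution and $|p|^2\le Ph/h$.

\begin{lemma}\label{lem:logdet}
Let $N(x)$ be a smooth nonnegative Hermitian matrix of size at most $3$, with $PN\ge0$. There is a continuous Hardy weight $V_N$ such that, for all constant vectors $\xi,\xi'$,
\[
|\nabla\langle N\xi,\xi'\rangle|^2\le V_N\langle N\xi,\xi\rangle\langle N\xi',\xi'\rangle .
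\]
\end{lemma}

\begin{proof}
By the strong maximum principle $\ker N(x)$ is independent of $x$, so we may assume $N>0$. Take $V_N=\sum_j\tr\big((N^{-1}\partial_jN)^2\big)$, for which the pointwise bound is clear. The function $L=\log\det N$ satisfies $V_N\le3|u|^2-\Delta L$ and $|\nabla L|^2\le3V_N$. Multiplying by $|\varphi|^2$ and integrating by parts gives $\int V_N|\varphi|^2\le12\|\varphi\|_P^2$.
\end{proof}

The following iteration is in the spirit of \cite{GV}.

\begin{lemma}\label{lem:iter}
Let $R\ge2$ and let $V$ be a bounded Hardy weight vanishing outside $B_{2R}$. There is a function $\omega\ge0$ with $\int_{B_{4R}}\omega\lesssim R^{-2}$ such that every bounded smooth supersolution $\zeta\ge0$ satisfies
\[
\G(V\zeta)\lesssim(\log R)\,\zeta+\omega\sup\zeta .
\]
\end{lemma}

\begin{proof}
Let $C_0$ be the Hardy constant and $y_k=(\G(V\zeta)-2C_0k\zeta)_+$. Where $y_k>0$ we have $2C_0\zeta\le y_{k-1}$. Kato's inequality gives $Py_k\le(2C_0)^{-1}Vy_{k-1}$, so $y_k\le(2C_0)^{-1}\G(Vy_{k-1})$. Thus $y_k\le\omega\sup\zeta$, where $\omega=(2C_0)^{-k}(\G V)^{k+1}1$.

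The operator $\G V\colon\varphi\mapsto\G(V\varphi)$ has norm at most $C_0$ for $\|\cdot\|_P$. Replacing $1$ by a cutoff equal to $1$ on $B_{2R}$, we get $\|\omega\|_P\lesssim2^{-k}R^{3/2}$. Sobolev's inequality gives $\int_{B_{4R}}\omega\lesssim2^{-k}R^4$. Take $k=\lceil6\log_2R\rceil$.
\end{proof}

For large $\rho$, let $\N_\rho$ be the set of points $x$ such that
\[
U\coloneqq|u|^2+|\nabla b|^2\le\rho^{-20}\quad\text{in }B_{10\rho}(x).
\]
Given such a point, use adapted coordinates centred at it, and put $b_0=|b(x)|$ and $x'=(x_1,x_2)$. In the radial gauge on $B_{10\rho}$ we have $A=A_0+O(\rho^{-8})$, where $A_0=\frac{b_0}2(x_1dx_2-x_2dx_1)$. Hence
\begin{equation}\label{eq:model}
\D=\D_0+O(\rho^{-8}),\qquad\D_0(\psi,\lambda)\coloneqq(D_{A_0}\psi,-D\lambda),
\end{equation}
with an error of order zero. The planar magnetic Laplacian is bounded below by $b_0$, so for compactly supported $\Psi$,
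\begin{equation}\label{eq:landau}
\|\D_0\Psi\|^2\ge\|\partial_3\Psi\|^2+2b_0\|\psi^2\|^2 .
\end{equation}

\begin{lemma}\label{lem:normal}
The function $\rho^{-100}1_{\R^3\setminus\N_\rho}$ is a Hardy weight. On $\N_\rho$ we have $\frac12-|b|\lesssim\rho^{-2}$, and hence $w\lesssim\rho^{-2}$.
\end{lemma}

\begin{proof}
The function $U$ is Lipschitz, and it is a Hardy weight by Lemma \ref{lem:logdet} with $N=M$. If $x\notin\N_\rho$, then $B=B_{11\rho}(x)$ contains a ball $B'$ of radius $c\rho^{-20}$ on which $U\ge\frac12\rho^{-20}$. By Poincar\'e's inequality,
\[
\int_B|\varphi|^2\lesssim\frac{|B|}{|B'|}\Big(\rho^2\int_B|\nabla\varphi|^2+\int_{B'}|\varphi|^2\Big)\lesssim\rho^{83}\int_B\big(|\nabla\varphi|^2+U|\varphi|^2\big).
\]
A covering with bounded overlap proves the first claim.

At a point of $\N_\rho$, take $\phi=\chi(x/\rho)e^{-b_0|x'|^2/4}$ in the coordinates above, with $\chi$ a standard cutoff. Then $\int|\nabla^{A_0}\phi|^2\le(b_0+C\rho^{-2})\int|\phi|^2$, uniformly in $b_0\in[0,\frac12]$. Now \eqref{eq:stab} gives $b_0\ge\frac12-C\rho^{-2}$.
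\end{proof}

\subsection{An almost conserved tensor}
For $\Psi=(\psi,\lambda)$ and $\Phi=(\phi,\mu)$ define the vector field
\[
\cur_k[\Psi,\Phi]\coloneqq\Re\big(\langle\gamma_k\psi,\phi\rangle-\langle\gamma_k\lambda,\mu\rangle\big),\qquad\cur[\Psi]\coloneqq\cur[\Psi,\Psi].
\]
It is divergence-free wherever $\D\Psi=\D\Phi=0$. In a given frame, split $\Psi$ into $\Psi^+=(\psi^1,\lambda^2)$ and $\Psi^-=(\psi^2,\lambda^1)$, and let $\perp$ denote the first two components of a vector. Then
\begin{equation}\label{eq:split}
\cur_3[\Psi]=|\Psi^+|^2-|\Psi^-|^2,\qquad|\cur[\Psi,\Phi]^\perp|\lesssim|\Psi^+||\Phi^-|+|\Psi^-||\Phi^+| .
\end{equation}
The zero modes give divergence-free fields, independent of the spinor basis,
\[
T_0\coloneqq\frac12\sum_a\cur[\Z_a],\qquad T_k\coloneqq-\frac12\sum_a\cur[\Z_{\gamma_k\eps_a},\Z_a]\quad(k=1,2,3).
\]
We define a two-tensor $S$, with rows $S_k$, by
\[
S_k\coloneqq\nu_k\,\cur[\Psi]+\tau K_k,\qquad K_k\coloneqq T_k-\nu_kT_0,\qquad\tau\coloneqq\frac{|\lambda|^2}{2h^2}.
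\]
Where $\D\Psi=0$,
\begin{equation}\label{eq:divS}
\div S_k=(\cur[\Psi]-\tau T_0)\cdot\nabla\nu_k+K_k\cdot\nabla\tau .
\end{equation}
The correction $\tau K_k$ is chosen to cancel the leading part of $\cur[\Psi]\cdot\nabla\nu_k$. Finally, set $\kappa\coloneqq(1+\gamma(\nu))\lambda$, $\Omega_R\coloneqq\{R<|x|<2R\}$ and
\[
\mathcal E(R)\coloneqq\int_{\Omega_R}\big|S-|\Psi|^2\nu\otimes\nu\big|+R\,|\div S|+w|\Psi|^2 .
\]

\begin{proposition}\label{prop:main}
Let $R$ exceed an absolute constant and let $\N=\N_{R^{1/100}}$. Suppose $\D\Psi=0$ in $\{R/2<|x|<4R\}$, and let $m$ be the integral of $|\Psi|^2$ over this set. Then $|S|\lesssim|\Psi|^2$ in $\Omega_R$, and
\begin{gather}
\mathcal E(R)\lesssim R^{-1/200}m+\sqrt m\,\|\kappa\|_{L^2(\Omega_R\cap\N)},\label{eq:main1}\\
\int_{\Omega_R}|\nabla\kappa|^2\lesssim R^{-2}(\log R)\,m .\label{eq:main2}
\end{gather}
\end{proposition}

\begin{proof}
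\emph{Step 1: localisation.} Multiply $\Psi$ by a standard cutoff which equals $1$ on $\{0.9R<|x|<2.5R\}$ and is supported in $\{0.6R<|x|<3R\}$. We keep the name $\Psi$. Then $(f_1,f_2)\coloneqq\D\Psi$ satisfies $\|\D\Psi\|^2\lesssim R^{-2}m$, and $\sup|\psi|^2\lesssim m$ by interior estimates. We use the notation of \eqref{eq:gram} and \eqref{eq:X} for this $\Psi$.

Set $\tilde\lambda=\lambda-\lambda_0$. Since $|u|^2+h\ge\frac12$, the equation
\[
(P_A+h)\tilde\psi=\gamma(p)\tilde\lambda-D_Af_1-uf_2
\]
has a finite energy solution, which is smooth and bounded. By \eqref{eq:dirac}, and because $|p|^2$ is a Hardy weight,
\begin{equation}\label{eq:tilde}
\|\tilde\lambda\|_P^2+\|\nabla^A\tilde\psi\|^2+\|\tilde\psi\|^2\lesssim R^{-2}m .
\end{equation}

\emph{Step 2: a maximum principle.} For $\xi=(t,\eps)\in\C\oplus\C^2$ put
\[
\phi=t\psi+z_\eps,\qquad\mu=t\lambda_0+M\eps,\qquad N_\xi(x)=\|\phi\|_x^2,\qquad\Phi_\xi=(\phi-t\tilde\psi,\mu).
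\]
Then $PN_\xi=|\phi|^2$. By \eqref{eq:gram} we have $\mu^a=\langle\phi,z_a\rangle_x$, so $|\mu^1|^2\le M_{11}N_\xi$ and $|\mu|^2\le2hN_\xi$ in any constant frame. By \eqref{eq:weitz},
\[
(P_A+h)(\phi-t\tilde\psi)=(h+\widehat F)\phi+\gamma(p)\mu .
\]
The second row of $h+\widehat F$ has length at most $\sqrt{2hM_{11}}$, and that of $\gamma(p)$ has length $|z_1|$. Also $PM_{11}=|z_1|^2$. Kato's inequality for the second component therefore gives, for every $s>0$,
\begin{align*}
(P+h)|\phi^2-t\tilde\psi^2|&\le\sqrt{2hM_{11}}\,|\phi|+\sqrt{2hN_\xi}\,|z_1|\\
&\le\tfrac1{\sqrt2}(P+h)\big(sN_\xi+s^{-1}M_{11}\big).
\end{align*}
The functions are bounded and the potential is at least $\frac12$, so the maximum principle applies. Optimising in $s$ gives $|\phi^2-t\tilde\psi^2|\le\sqrt{2M_{11}N_\xi}$. The first component is treated in the same way, with $M_{22}\le2h$ in place of $M_{11}$. Thus, at any point and in a frame adapted there,
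\begin{equation}\label{eq:point}
|\Phi_\xi^-|\lesssim\sqrt{gN_\xi},\qquad|\Phi_\xi|\lesssim\sqrt{hN_\xi}.
\end{equation}

\emph{Step 3: the weight.} Let $N$ be the matrix of the Hermitian form $\xi\mapsto N_\xi$. By Lemmas \ref{lem:logdet} and \ref{lem:normal},
\[
V\coloneqq1_{\Omega_R}\big(V_N+|u|^2+R^{-2}+R^{-1}1_{\R^3\setminus\N}\big)
\]
is a bounded Hardy weight. The kernel $\Xi$ is symmetric and vanishes when both variables are outside $B_{4R}$. So \eqref{eq:X} gives
\[
\int VX^2\le2\int_{B_{4R}}\G(V\zeta_y)(y)\,dy .
\]
We have $\sup\zeta_y\lesssim m$, since $\G(|p|^2)\le h$ and $\G(|\psi|^2)\lesssim m$. Lemma \ref{lem:iter} and \eqref{eq:zeta} therefore bound the right-hand side by $CR^{-2}(\log R)m$. Together with \eqref{eq:tilde}, this shows that
\begin{equation}\label{eq:Y}
\int_{\Omega_R}VY^2\lesssim R^{-2}(\log R)\,m,\qquad Y\coloneqq X+|\tilde\psi|+|\tilde\lambda|+V^{-1/2}|\nabla\tilde\lambda| .
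\end{equation}

\emph{Step 4: estimates at a point.} Fix $x\in\Omega_R$, a frame adapted at $x$, and the number $\sigma$ of Lemma \ref{lem:alg}. The frame and $\sigma$ are held constant when differentiating, and all estimates in this step are at $x$. Let
\[
\Psi'=(\psi',\lambda')\coloneqq\Psi-\sigma\Z_2=\Phi_{(1,-\sigma\eps_2)}+(\tilde\psi,\tilde\lambda),\qquad W\coloneqq|\Psi|+h|\sigma| .
\]
Then $\D\Psi'=0$ near $x$. By the choice of $\sigma$, the second components of $\lambda'$ and $\tilde\lambda$ agree at $x$, and $h|\sigma|\le|\lambda|+|\tilde\lambda|$. From \eqref{eq:point} and Lemma \ref{lem:alg},
\begin{gather}
|\Z_2|\lesssim h,\qquad|\Z_2^-|+|\Z_1|\lesssim h\sqrt w,\qquad|\Z_1^-|\lesssim hw,\label{eq:sizeZ}\\
|\Psi'^-|+|\lambda'|+\sqrt w\,|\Psi'|+wW\lesssim Y,\qquad|\Psi'|\lesssim W.\label{eq:sizePsi}
\end{gather}
Lemma \ref{lem:logdet} and \eqref{eq:gram} give
\begin{gather*}
|\nabla h|\lesssim h\sqrt V,\qquad|\nabla M_{21}|\lesssim h\sqrt{Vw},\qquad|\nabla M_{11}|\lesssim hw\sqrt V,\\
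|\nabla\lambda'^{\,1}|+\sqrt w\,|\nabla\lambda'^{\,2}|\lesssim\sqrt V\,Y .
\end{gather*}
Derivatives along $e_3$ are smaller. Indeed, every solution of $\D(\phi,\mu)=0$ satisfies
\[
\partial_3\mu^2=(\partial_1+i\partial_2)\mu^1+\bar u\phi^2 .
\]
Applied to $\Z_1$ and $\Psi'$, with $|u|\le\sqrt V$, this gives $|\partial_3M_{21}|\lesssim hw\sqrt V$ and $|\partial_3\lambda'|\lesssim\sqrt VY$. Now use $M_{21}(x)=0$ and the identities
\[
1-\nu_3=\frac{M_{11}}h,\qquad\nu_1+i\nu_2=-\frac{M_{21}}h,\qquad\frac\lambda h=\sigma(1-\gamma(\nu))\eps_2+\frac{\lambda'}h .
\]
We obtain
\begin{equation}\label{eq:grad}
\begin{aligned}
|\nabla\nu|&\lesssim\sqrt{Vw},&\qquad|\partial_3\nu|+|\nabla\nu_3|&\lesssim w\sqrt V,\\
h^2|\nabla\tau|&\lesssim\sqrt{V/w}\;YW,&h^2|\partial_3\tau|&\lesssim\sqrt V\,YW .
\end{aligned}
\end{equation}
Since $\kappa=\sigma h(1-|\nu|^2)\eps_2+(1+\gamma(\nu))\lambda'$ and $1+\gamma(\nu(x))=\operatorname{diag}(2-w,w)$, these bounds also give $|\nabla\kappa|\lesssim\sqrt VY$. With \eqref{eq:Y}, this proves \eqref{eq:main2}.

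We turn to the vector fields in \eqref{eq:divS}. At $x$,
\[
K_1=-\cur[\Z_1,\Z_2],\qquad K_2=-\cur[\Z_1,i\Z_2],\qquad K_3=\tfrac w2\,\cur[\Z_2]-\tfrac{2-w}2\,\cur[\Z_1].
\]
So \eqref{eq:split} and \eqref{eq:sizeZ} give
\begin{equation}\label{eq:K}
|K_k|\lesssim h^2\sqrt w,\qquad|K_k^\perp|\lesssim h^2w .
\end{equation}
In particular $|S|\lesssim|\Psi|^2$. Next,
\[
\cur[\Psi]-\tau T_0=\cur[\Psi',\Psi'+2\sigma\Z_2]+\big(|\sigma|^2-\tfrac\tau2\big)\cur[\Z_2]-\tfrac\tau2\,\cur[\Z_1].
\]
The last term is $O(wW^2)=O(YW)$. The middle term is $O(YW)$ as well, because
\[
4h^2\big||\sigma|^2-\tfrac\tau2\big|\lesssim W|\lambda-2h\sigma\eps_2|\le W(g|\sigma|+|\lambda'|)\lesssim YW .
\]
Estimating the first term by \eqref{eq:split}, \eqref{eq:sizeZ} and \eqref{eq:sizePsi}, we get
\begin{equation}\label{eq:J}
|\cur[\Psi]-\tau T_0|\lesssim YW/\sqrt w,\qquad|(\cur[\Psi]-\tau T_0)^\perp|\lesssim YW .
\end{equation}
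Insert \eqref{eq:grad}, \eqref{eq:K} and \eqref{eq:J} in \eqref{eq:divS}, separating the direction $e_3$ from the other two. This gives the first of the bounds
\begin{equation}\label{eq:Sbounds}
|\div S|\lesssim\sqrt{Vw}\;YW,\qquad\big|S-|\Psi|^2\nu\otimes\nu\big|\lesssim\sqrt w\,W^2+W|\Psi^-| .
\end{equation}
The second follows from \eqref{eq:split} and \eqref{eq:K}.

\emph{Step 5: integration.} Choose the adapted frames measurably and put $\rho=R^{1/100}$. By \eqref{eq:tilde} and Hardy's inequality, $\int_{\Omega_R}W^2\lesssim m$. On $\Omega_R\setminus\N$ we have $V\ge R^{-1}$, so
\[
\int_{\Omega_R\setminus\N}Y^2\lesssim R^{-1}(\log R)\,m .
\]
Using $wW^2\lesssim YW$ off $\N$ and Lemma \ref{lem:normal} on $\N$, we obtain $\int_{\Omega_R}wW^2\lesssim\rho^{-2}m$.

It remains to estimate $\Psi^-$. Off $\N$ we use $|\Psi^-|\lesssim Y+\sqrt wW$. On $\N$ we use $|\lambda^1|\le|\kappa|$. For $x\in\Omega_R\cap\N$, apply \eqref{eq:model} and \eqref{eq:landau} to a cutoff of $\Psi$, noting that $b_0\ge\frac14$. This gives
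\[
\int_{B_\rho(x)}|\psi^2|^2\lesssim\rho^{-2}\int_{B_{2\rho}(x)}|\Psi|^2 .
\]
The direction of $b$ varies by $O(\rho^{-9})$ on this ball, so the same bound holds in pointwise adapted frames. A covering argument yields
\[
\int_{\Omega_R}|\Psi^-|^2\lesssim\rho^{-2}m+\int_{\Omega_R\cap\N}|\kappa|^2 .
\]
By \eqref{eq:Sbounds}, \eqref{eq:Y} and Cauchy--Schwarz,
\[
\mathcal E(R)\lesssim\rho^{-1}\sqrt{\log R}\;m+\sqrt m\,\|\kappa\|_{L^2(\Omega_R\cap\N)},
\]
which implies \eqref{eq:main1}.
\end{proof}

\subsection{Classification in $\R^3$}
Suppose $\Psi\in L^2$ solves $\D\Psi=0$ in $\{|x|>r/2\}$, with $r$ large. Put
\[
R_k=2^kr,\qquad m_k=\int_{\Omega_{R_k}}|\Psi|^2,\qquad m_k^*=m_{k-1}+m_k+m_{k+1}.
\]
Since $|\kappa|\le2|\Psi|$, \eqref{eq:main1} always gives $\mathcal E(R_k)\lesssim m_k^*$ for $k\ge0$. Let $a(t)\ge0$ be a Lipschitz function vanishing on $[0,r]$, with $a$ and $ta'$ bounded and $ta'\ge-a/2$. Pair $\div S$ with the vector field $a(|x|)x$ and integrate by parts. There is no boundary term at infinity, because $S$ is integrable. Moreover
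\[
\sum_{j,k}\nu_j\nu_k\,\partial_j\big(a(|x|)x_k\big)\ge\tfrac12a|\nu|^2\ge a\big(\tfrac12-w\big).
\]
We arrive at the Pohozaev inequality
\begin{equation}\label{eq:poho}
\int a(|x|)|\Psi|^2\lesssim\sum_{k\ge0}\ \sup_{[R_k,2R_k]}(a+t|a'|)\ \mathcal E(R_k).
\end{equation}

We first use it to show that the defect is extremely small in almost normal regions. Such a region supports many independent sources, whereas by \eqref{eq:main2} only a few linear conditions per scale are needed to make $\kappa$ negligible.

\begin{lemma}\label{lem:super}
For every $\ell\ge1$ there is $\rho_\ell$ such that $g\le\rho^{-\ell}$ on $\N_\rho$ whenever $\rho\ge\rho_\ell$.
\end{lemma}

\begin{proof}
Suppose, after a translation, that $0\in\N_\rho$ and $g(0)>\rho^{-\ell}$, with $\rho$ large depending on $\ell$. For a unit spinor $\eps$, the Lipschitz supersolution $\langle M\eps,\eps\rangle$ exceeds $\frac12\rho^{-\ell}$ on a ball of radius $c\rho^{-\ell}$. Since $|u|^2\le\rho^{-20}$ on $B_{10\rho}$, the weak Harnack inequality holds at scale $\rho$ with an absolute constant. It gives $g\gtrsim\rho^{-4\ell-3}$ on $B_{2\rho}$. By Lemma \ref{lem:solve},
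\[
\|\Psi_f\|^2\le\rho^{8\ell+10}\|f\|^2\qquad\text{for all }f\in C_c^\infty(B_\rho;\C^2).
\]

We work in the coordinates and gauge of \eqref{eq:model}, where $\frac14\le b_0\le\frac12$. Let $\mathcal L$ be the span of the lowest Landau level states
\[
(x_1+ix_2)^je^{-b_0|x'|^2/4}\,\eps_1,\qquad0\le j\le\rho .
\]
Every $\phi\in\mathcal L$ satisfies $D_{A_0}\phi=0$ and $\int_{\R^2}|x'|^2|\phi|^2\lesssim\rho\int_{\R^2}|\phi|^2$. Fix $\chi\in C_c^\infty(B_{\rho/2};[0,1])$ equal to $1$ on $B_{\rho/4}$, and let $f=\chi\phi$ and $\Psi=\Psi_f$. If $\int_{\R^2}|\phi|^2=1$, then
\begin{equation}\label{eq:source}
\|f\|^2\le\rho,\qquad\int\langle f,\phi\rangle\gtrsim\rho,\qquad\|\Psi\|^2\le\rho^{8\ell+11}.
\end{equation}

Take $r=\rho$ and $k_1=\lceil2(8\ell+11)\log_2\rho\rceil$. By Weyl's law, the Neumann Laplacian of $\Omega_R$ has $O(\log^3R)$ eigenvalues below $R^{-2}\log^2R$. For each $R=R_k$ with $0\le k\le k_1$, we require both components of $\kappa$ to be orthogonal to the corresponding eigenfunctions. These are at most $C_\ell\log^4\rho$ linear conditions on $\phi$, while $\dim\mathcal L>\rho$. Hence some normalised $\phi\in\mathcal L$ satisfies all of them. For this choice \eqref{eq:main2} gives $\int_{\Omega_{R_k}}|\kappa|^2\lesssim m_k^*/\log R_k$. So by \eqref{eq:main1},
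\[
\mathcal E(R_k)\lesssim\theta m_k^*\quad\text{for }0\le k\le k_1,\qquad\theta\coloneqq(\log\rho)^{-1/2}.
\]
Apply \eqref{eq:poho} with $a(t)=\min\{(t-\rho)_+/\rho,\sqrt{2\rho/t}\}$. The scales $k>k_1$ contribute at most $C2^{-k_1/2}\|\Psi\|^2\le C$, so
\[
\sum_{k\ge1}2^{-k/2}m_k\lesssim\theta\sum_{k\ge-1}2^{-k/2}m_k+1 .
\]
Absorbing the terms with $k\ge1$ gives $m_1\lesssim\theta\int_{B_{2\rho}}|\Psi|^2+1$.

Let $\eta\in C_c^\infty(B_{4\rho})$ be a standard cutoff equal to $1$ on $B_{2\rho}$. By \eqref{eq:model}, \eqref{eq:landau} and Poincar\'e's inequality in $x_3$,
\[
\|\eta\Psi\|^2\lesssim\rho^2\|\D(\eta\Psi)\|^2\lesssim\rho^3+m_1 .
\]
The last two estimates imply $m_1\lesssim\theta\rho^3$ and $\|\eta\Psi\|^2\lesssim\rho^3$. Finally, $\D_0(\eta\Psi)$ is orthogonal to $(\phi,0)$, so
\[
\int\langle f,\phi\rangle\lesssim\big(\rho^{-1}\sqrt{m_1}+\rho^{-8}\|\eta\Psi\|\big)\|\phi\|_{L^2(B_{4\rho})}\lesssim\sqrt\theta\,\rho .
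\]
For large $\rho$ this contradicts \eqref{eq:source}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
We show that \eqref{eq:contra} is impossible. Choose $0\le\chi\in C_c^\infty$ such that $f=\chi z_1\not\equiv0$, and let $\Psi=\Psi_f$ be given by Lemma \ref{lem:solve}. By interior estimates, $\Psi$ is bounded and tends to zero at infinity. Constants $C$ may now depend on $\Psi$ and on the solution.

By \eqref{eq:weitz}, $P\lambda=\gamma(\bar p)\psi+\bar uf$. For a unit spinor $\eps$, the maximum principle gives
\[
|\langle\lambda,\eps\rangle|\le\G(|\psi||z_\eps|)+\G|f|\le\big(\G(|\psi|^2)\,\langle M\eps,\eps\rangle\big)^{1/2}+C\langle M\eps,\eps\rangle .
\]
In the second inequality we used \eqref{eq:riesz} and the positivity of $g$ on the support of $f$. As $\G(|\psi|^2)$ is bounded, we have $|\lambda^1|\le C\sqrt g$ in adapted frames. Hence $|\kappa|\le C\sqrt g$ on $\N_\rho$, where $h\ge\frac14$. By Lemma \ref{lem:super}, the norm of $\kappa$ in \eqref{eq:main1} is at most $R^{-2}$ for large $R$. So, for $r$ large,
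\[
\mathcal E(R_k)\le Cr^{-1/200}m_k^*+CR_k^{-2}\qquad\text{for all }k\ge0 .
\]

Apply \eqref{eq:poho} with $a(t)=\min\{(t-r)_+,L\}$, where $L\ge r$:
\[
\sum_{k\ge1}\min\{R_k,L\}\,m_k\le Cr^{-1/200}\sum_{k\ge-1}\min\{R_k,L\}\,m_k+C .
\]
Both sums are finite. Fix $r$ so large that the terms with $k\ge1$ can be absorbed, and let $L\to\infty$. We obtain $\int|x||\Psi|^2<\infty$.

Now let $\eta_R$ be a standard cutoff equal to $1$ on $B_R$ and supported in $B_{2R}$. Since $\Z_1$ is a bounded zero mode, for large $R$ we have
\[
0<\int\chi|z_1|^2=-\int\langle\Psi,\D(\eta_R\Z_1)\rangle\le C\Big(R\int_{\Omega_R}|\Psi|^2\Big)^{1/2}.
\]
The right-hand side tends to zero as $R\to\infty$. This contradiction concludes the proof.
\end{proof}

\end{document}
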